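\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\de}{\delta}
\newcommand{\vt}{\vartheta}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\KK}{\mathfrak{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Regularization of arbitrary point vortex equilibria]
{Regularization of arbitrary point vortex equilibria for the planar Euler equation}
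\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every critical point of the Kirchhoff--Routh function of a bounded smooth planar domain is the limit of smooth stationary solutions of the incompressible Euler equation. No stability or non-degeneracy is assumed, the strengths may have either sign, and the domain may be multiply connected. The vortices have exactly the prescribed circulations and centers, and their rescaled profiles converge in $C^\infty$ to a nonnegative radial function. Away from the vortices, the flow agrees with the point vortex flow to every order in the core size.

Each vortex is allowed a vanishingly small part of the opposite sign, and we show that this cannot be avoided. In a simply connected domain with impermeable boundary, no stationary classical vorticity of one sign is supported near a fold point of the Robin function.
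\end{abstract}

\maketitle

\section{Introduction and main results}

A stationary flow of an ideal fluid in a bounded smooth domain $\Om\subset\R^2$ solves
\begin{equation}\label{euler}
(\mathbf v\cdot\nabla)\mathbf v=-\nabla P,\qquad \nabla\cdot\mathbf v=0 .
\end{equation}
Write $x^\perp=(x_2,-x_1)$, $\{u,w\}=(\nabla u)^\perp\cdot\nabla w$ and $\Gamma(x)=-\frac1{2\pi}\ln|x|$. Let $G(x,y)=\Gamma(x-y)+H(x,y)$ be the Dirichlet Green function of $-\Delta$ in $\Om$. We use the same letters for kernels and for their integral operators.

Fix a harmonic function $\psi_0$ in $\Om$, which carries the flux through $\partial\Om$. We call a vorticity $\omega\in C^1_c(\Om)$ \emph{stationary} if
\begin{equation}\label{stat}
\{\psi,\omega\}=0,\qquad \psi=G\omega+\psi_0 .
\end{equation}
In this case $\omega\nabla\psi$ is curl free in $\R^2$, so it equals $\nabla B$ for some $B$. Then $\mathbf v=(\nabla\psi)^\perp$ and $P=-B-\frac12|\mathbf v|^2$ solve \eqref{euler}, and $\mathbf v$ has the same boundary flux as $(\nabla\psi_0)^\perp$.

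Point vortices of strengths $\kappa_1,\dots,\kappa_m$ at distinct points $x_1^*,\dots,x_m^*$ are in equilibrium when these points form a critical point of the Kirchhoff--Routh function (see \cite{Lin})
\begin{equation}\label{KR}
\mathcal W(x_1,\dots,x_m)=\frac12\sum_{i\ne j}\kappa_i\kappa_jG(x_i,x_j)+\frac12\sum_i\kappa_i^2H(x_i,x_i)+\sum_i\kappa_i\psi_0(x_i).
\end{equation}
Their stream function is $\psi_*=\psi_0+\sum_i\kappa_iG(\cdot,x_i^*)$. The regularization problem asks which of these singular flows are limits of regular stationary flows.

Turkington \cite{T} and Smets and Van Schaftingen \cite{SV} regularized a single vortex at a maximum point of $\mathcal W$. Cao, Liu and Wei \cite{CLW} treated $m$ positive vortices at any \emph{stable} critical point, that is, one which persists under $C^1$-small perturbations of $\mathcal W$, in a simply connected domain. They allowed both signs in \cite{CLW2}. Vortex patches and Lipschitz vorticities near non-degenerate critical points were constructed in \cite{Wan,CPY,LWZ}. See \cite{HW} for patches in the whole plane, and \cite{CWZ} for general monotone profiles at isolated maximum points. Conversely, concentrated vortices can only converge to critical points of $\mathcal W$ \cite{CGPY,WZ}.

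As far as we know, all existence results rely on some form of stability, extremality or non-degeneracy, possibly modulo symmetries. Our main result removes this hypothesis.

\begin{theorem}\label{th1}
Let $\Om\subset\R^2$ be a bounded smooth domain, let $\psi_0$ be harmonic in $\Om$, and let $\kappa_1,\dots,\kappa_m\in\R\setminus\{0\}$. Let $\Theta\in C_c^\infty(B_1\setminus\{0\})$ be radial and nonnegative, with $\int\Theta=1$. Then for every critical point $(x_1^*,\dots,x_m^*)$ of $\mathcal W$ and all small $\ep>0$ there is a stationary vorticity
\[
\omega_\ep(x)=\sum_{i=1}^m\frac{\kappa_i}{\ep^2}\,\Theta_{i,\ep}\Bigl(\frac{x-x_i^*}{\ep}\Bigr),\qquad \Theta_{i,\ep}\in C_c^\infty(B_1),
\]
with the following properties:
\begin{enumerate}
\item[(i)] $\int\Theta_{i,\ep}=1$ and $\int y\,\Theta_{i,\ep}(y)\,dy=0$;
\item[(ii)] $\Theta_{i,\ep}\to\Theta$ in $C^k$ as $\ep\to0$, for every $k$;
\item[(iii)] $\|G\omega_\ep+\psi_0-\psi_*\|_{C^k(F)}=O(\ep^k)$ for every $k$ and every compact $F\subset\overline\Om\setminus\{x_1^*,\dots,x_m^*\}$.
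\end{enumerate}
Conversely, such a family exists only at critical points of $\mathcal W$.
\end{theorem}

\begin{remark}
Taking for $\psi_0$ the harmonic stream function of a given boundary flux, we obtain the conclusion of \cite[Theorem 1.1]{CLW} at every critical point. By approximation and a diagonal argument, $\Theta$ may be replaced by any radial probability density in $L^q(B_1)$, $1\le q<\infty$, with convergence in $L^q$ in (ii).
\end{remark}

The solutions of \cite{CLW} have nonnegative vorticity. In Theorem \ref{th1} the negative part of $\Theta_{i,\ep}$ tends to zero uniformly, but it need not vanish. Our second result shows that in general it cannot vanish. Let $R(x)=H(x,x)$ be the Robin function, so that $\mathcal W=\frac12\kappa_1^2R$ when $m=1$ and $\psi_0=0$. We call $x^*$ a \emph{fold point} of $R$ if, for some unit vector $e$,
\[
\nabla R(x^*)=0,\qquad D^2R(x^*)e=0,\qquad \partial_e^3R(x^*)\ne0 .
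\]

\begin{theorem}\label{th2}
Let $\Om$ be bounded, smooth and simply connected, let $\psi_0=0$, and let $x^*$ be a fold point of $R$. Then there is $\de>0$ such that every nonzero stationary $\omega\in C^1_c(B_\de(x^*))$ changes sign. Domains with a fold point exist: for small real $\tau\neq0$, the origin is a fold point for the image of the unit disc under $w\mapsto w/(1-w^2/3)+\tau w^4$.
\end{theorem}

\begin{remark}
Theorem \ref{th2} assumes no bound on $\omega$, no relation $\omega=f(\psi)$, and nothing about the shape of the support. So the stability hypothesis of \cite{CLW} cannot simply be dropped for vorticities of one sign, whatever nonlinearity is used. We do not classify the degenerate critical points that do admit such vorticities.
\end{remark}

The usual reduction adjusts the positions of the vortices, and this is where stability is needed. We keep the positions fixed and adjust the higher multipole moments. To make these moments free parameters, we place a small and weak polygon of vortices in the hole of $\Theta$. The stationary centered polygon is classical \cite{A}. Our use of the identities for force and torque to remove three equations is as in \cite{HW}. The finite dimensional problem is solved through a regular zero of a quadratic map, a device familiar from control theory \cite[Chapter 20]{AS}.

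Theorem \ref{th2} rests on a quantitative version of the argument that combines the Pohozaev identity with the isoperimetric inequality. That argument was used to prove radial symmetry by Lions \cite{Lions} and, for the Euler equation, by G\'omez-Serrano, Park, Shi and Yao \cite{GPSY}.

Section 2 constructs vortices with adjustable moments. Section 3 reduces \eqref{stat} to finitely many equations and studies them. The theorems are proved in Section 4. The estimates for nonnegative vorticity are in the appendix.

\section{Approximate solutions}

We identify $\R^2$ with $\C$ and write $\mm_k(\nu)=\int z^k\,d\nu$ for the moments of a measure or a density. Let $\KK$ be the three dimensional space of rigid vector fields $X(x)=a+bx^\perp$. For $X\in\KK$ and $\vt\in C_c^1(\R^2)$ we have
\begin{gather}
\int\vt\,X\cdot\nabla(\Gamma*\vt)=0,\label{self}\\
\{\Psi,\vt\}=0\quad\Longrightarrow\quad\int\vt\,X\cdot\nabla\Psi=0.\label{bal}
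\end{gather}
The first identity holds because $(X(x)-X(y))\cdot(x-y)=0$. For the second, write $X=(\nabla q)^\perp$ and integrate by parts.

Fix an integer $\ell\ge1$. We first describe how a radial vortex responds to a perturbation of its stream function. Let $\theta\in C_c^\infty(B_1)$ be radial, nonnegative and constant near $0$, with $\int\theta=1$. Let $K=\{r_1\le|y|\le r_2\}$, with $0<r_1<r_2<1$, contain $\operatorname{supp}\nabla\theta$ in its interior. Put $U=\Gamma*\theta+\eta\Gamma$ in either of the cases
\[
\text{(a)}\ \ \theta(0)>0,\ \eta=0;\qquad\qquad \text{(b)}\ \ \theta(0)=0,\ 0<\eta<\tfrac12 .
\]

\begin{lemma}\label{layer}
There is a smooth map $g\mapsto\sigma[g]$ from a ball about $0$ in $C^\ell(K)$ to $C^\ell(K)$, with $\sigma[0]=0$, such that $\sigma[g]$ vanishes near $\partial K$, is smooth if $g$ is, and, extended by zero, satisfies
\begin{equation}\label{layereq}
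\{U+\Gamma*\sigma[g]+g-\lambda\cdot y,\ \theta+\sigma[g]\}=0\quad\text{in }K
\end{equation}
for some $\lambda\in\R^2$ depending on $g$.

In case (b) we have $\lambda=0$. Moreover, there is $p=p(\theta,\ell)\geq1$ such that the ball has radius $\eta^p$ and $\|D\sigma\|+\|D^2\sigma\|\le\eta^{-p}$ on it. Finally, in this case there are numbers $0<|T_k|\le C_k/\eta$, $k\ge1$, such that
\begin{equation}\label{trans}
T_k\,\mm_k\bigl(\nu+D\sigma[0](\Gamma*\nu)\bigr)=\mm_k(\nu)
\end{equation}
for every finite signed measure $\nu$ with compact support in $B_{r_1}$.
\end{lemma}

\begin{proof}
In case (a), read $\eta$ as $1$ in all the estimates. The exponent $p$ may grow from line to line.

Let $Z=-U'$. The function $2\pi rZ=\eta+\int_{B_r}\theta$ is positive and nondecreasing, and $Z\ge c\eta$ on $[r_1,1]$. Hence $\theta=f(U)$ with $f\in C^\infty(\R)$ and $|f^{(j)}|\le C_j\eta^{-2j}$. The potential $V=f'(U)$ is supported in the interior of $K$. Set
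\[
\mathcal L_k=-\partial_r^2-r^{-1}\partial_r+k^2r^{-2}-V .
\]
Differentiating $-\Delta U=f(U)$ gives $\mathcal L_1Z=0$. So if $\mathcal L_k\chi=F$, then $\xi=\chi/Z$ solves
\begin{equation}\label{wr}
(rZ^2\xi')'=(k^2-1)r^{-1}Z^2\xi-rZF .
\end{equation}
We have $Z(t)\le Z(r)/r_1$ for $r_1\le t\le r\le1$, and $|Z'/Z|(r_1)=1/r_1$. Integrating \eqref{wr}, dividing by $rZ^2$ and using Gronwall's inequality, we obtain
\begin{equation}\label{ode}
\|\chi\|_{C^1[r_1,1]}\le C_k\eta^{-1}\bigl(|\chi(r_1)|+|\chi'(r_1)|+\|F\|_\infty\bigr).
\end{equation}
For $k\ge1$, let $u_k$ solve $\mathcal L_ku_k=0$ with $u_k=r^k$ for $r\le r_1$. Define $T_k$ by $u_k=T_kr^k+T_k'r^{-k}$ for $r\ge r_2$. Then $|T_k|\le C_k/\eta$ by \eqref{ode}. In case (b), the constancy of $r(Zu_1'-Z'u_1)$ gives $T_1=\eta/(1+\eta)$.

For $\sigma$ supported in $K$, let $\mathcal N\sigma$ be $\Gamma*\sigma$ minus its Taylor polynomial at $0$, of degree $1$ in case (a) and of degree $0$ in case (b). We claim that
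\begin{equation}\label{apriori}
\varphi-\mathcal N(V\varphi)=g\quad\Longrightarrow\quad\|\varphi\|_{C^\ell(K)}\le\eta^{-p}\|g\|_{C^\ell(K)} .
\end{equation}
The function $\chi=\mathcal N(V\varphi)$ solves $-\Delta\chi-V\chi=Vg$ in $\R^2$. Let $\chi_k(r)$ be its Fourier coefficients in polar coordinates $(r,\tau)$. The coefficient $\chi_0$, and in case (a) also $\chi_{\pm1}$, vanishes for $r\le r_1$ and is bounded by \eqref{ode}. In case (b), write $\chi_1=\tilde\chi+cu_1$ with $\tilde\chi=0$ for $r\le r_1$. Then \eqref{ode} bounds $\tilde\chi$. It also bounds $cT_1$, because $\chi_1$ decays at infinity.

Let $\chi^\#$ be the sum of the modes $|k|\ge2$. It is $O(r^2)$ at $0$ and $O(r^{-2})$ at infinity. Since $\mathcal L_1Z=0$,
\[
\int Vg\chi^\#=\int\bigl(|\nabla\chi^\#|^2-V|\chi^\#|^2\bigr)
=\int\Bigl(Z^2\Bigl|\partial_r\frac{\chi^\#}Z\Bigr|^2+\frac{|\partial_\tau\chi^\#|^2-|\chi^\#|^2}{r^2}\Bigr)\ge3\int\frac{|\chi^\#|^2}{r^2}.
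\]
Altogether $\|\varphi\|_{L^2(K)}\le\eta^{-p}\|g\|_\infty$. The operator $\mathcal NV$ maps $L^2$ to $C^0$ and $C^j$ to $C^{j+1}$, with norms bounded by powers of $1/\eta$. This proves \eqref{apriori}. By the Fredholm alternative, $I-\mathcal NV$ is invertible on $C^\ell(K)$.

Now consider the equation
\[
\varphi=\mathcal N\sigma+g,\qquad\sigma=f(U+\varphi)-f(U).
\]
If $\|\varphi\|_\infty\le c\eta$ with $c$ small, then $\sigma$ vanishes in a fixed neighborhood of $\partial K$. The inverse of the linearization and the derivatives of $f$ are bounded by powers of $1/\eta$. The contraction mapping theorem therefore gives $\sigma[g]$ with the stated bounds. It is smooth for smooth $g$ by bootstrapping, and \eqref{layereq} follows from $\theta+\sigma=f(U+\varphi)$.

It remains to prove \eqref{trans}. The function $Y=u_k(r)e^{\ii k\tau}$ satisfies $Y=T_kz^k+\Gamma*(VY)$ and $\int VY=0$. The function $\dot\sigma=D\sigma[0](\Gamma*\nu)$ satisfies $\dot\sigma=V\,(\Gamma*(\dot\sigma+\nu)-\text{const})$. Hence
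\[
\int\dot\sigma Y=\int\Gamma*(VY)\,d(\dot\sigma+\nu)=\int\dot\sigma Y+\mm_k(\nu)-T_k\mm_k(\dot\sigma+\nu).
\]
This is \eqref{trans}. Since $\nu$ is arbitrary, it also shows that $T_k\ne0$.
\end{proof}

Let $\mathcal H$ be the Banach space of bounded harmonic functions on $B_2$.

\begin{definition}
A \emph{core of order $N$} is a $C^1$ map $(A,\beta)\mapsto\vt[A,\beta]$ from a neighborhood of $0$ in $\mathcal H\times\C^N$ to $C^\ell(\overline{B_1})$, with values in $C_c^\infty(B_1)$, such that
\begin{enumerate}
\item[(C1)] $\mm_0(\vt)=1$ and $\mm_k(\vt)=\beta_k$ for $1\le k\le N$;
\item[(C2)] if $\int\vt\,X\cdot\nabla A=0$ for all $X\in\KK$, then $\{\Gamma*\vt+A,\vt\}=0$.
\end{enumerate}
\end{definition}

Thus a core has prescribed moments, and it is stationary in the external field $A$ as soon as the force and the torque on it vanish.

\begin{lemma}\label{polygon}
There exist cores of every order $N$.
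\end{lemma}

\begin{proof}
Step 1. The ansatz. Fix $\theta$ as in case (a), and put $\theta[a]=\theta+\sigma[a]$ for small $a\in\mathcal H$. Here we apply Lemma \ref{layer} with $\ell+2$ in place of $\ell$, so that translates of $\theta[a]$ are $C^1$ functions of all parameters with values in $C^\ell$.

Let $n>2N$ and $\zeta=e^{2\pi\ii/n}$. Take positions $z_j$ and real strengths $\gamma_j$ close to
\[
z_0^0=0,\quad\gamma_0^0=-\frac{n-1}{n+1},\qquad z_j^0=\frac{\zeta^j}2,\quad\gamma_j^0=\frac2{n+1}\quad(1\le j\le n).
\]
For small $\rho>0$ put $\vt=\sum_{j=0}^n\vt_j$, where $\vt_j(y)=\gamma_j\rho^{-2}\theta[a_j]((y-z_j)/\rho)$. We determine the $a_j$ from
\begin{gather*}
a_j(w)=\gamma_j^{-1}\bigl(\Psi_j(z_j+\rho w)-\Psi_j(z_j)\bigr),\\
\Psi_j(y)=A(y)+\sum_{l\ne j}\gamma_l\int\Gamma(y-z_l-\rho w)\,\theta[a_l](w)\,dw .
\end{gather*}
This system makes sense for $\rho$ near $0$, and at $\rho=0$ it reads $a_j=0$. So the implicit function theorem gives the $a_j$ as $C^1$ functions of $(\rho,A,z,\gamma)$. The moments of $\vt$ and the forces $F_j=\int\vt_j\nabla\Psi_j$ extend as $C^1$ functions through $\rho=0$. For $\rho=0$ and $A=0$,
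\[
\mm_k=\sum_j\gamma_jz_j^k,\qquad F_j=-\frac{\gamma_j}{2\pi}\overline{E_j},\qquad E_j=\sum_{l\ne j}\frac{\gamma_l}{z_j-z_l}.
\]
Define the three dimensional real space
\[
\mathcal Y=\bigl\{(F_0,\dots,F_n):\ F_j=\ii t\zeta^j\ \text{for }1\le j\le n,\text{ with some }t\in\R\bigr\}.
\]

Step 2. At $(z^0,\gamma^0)$ we have $F=0$ and $(\mm_0,\dots,\mm_N)=(1,0,\dots,0)$, and the derivative of
\[
(z,\gamma)\mapsto(F\bmod\mathcal Y,\ \mm_0,\dots,\mm_N)\in(\C^{n+1}/\mathcal Y)\times\R\times\C^N
\]
is onto.

To check this we may rescale to $z_j^0=\zeta^j$ and $\gamma_j^0=1$ for $j\geq1$, and $\gamma_0^0=-\frac{n-1}2$. Let $\Sigma_k=\sum_{l=1}^{n-1}\zeta^{lk}/(1-\zeta^l)$. Then $\Sigma_0=\frac{n-1}2$, which gives $E_j=0$ for $j\ge1$. The values of $E_0$ and of the moments follow by symmetry. From $\Sigma_k-\Sigma_{k+1}=\sum_{l=1}^{n-1}\zeta^{lk}$ we get $\Sigma_k=k-\frac{n+1}2$ for $1\le k\le n$. Hence
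\[
\sum_{l=1}^{n-1}\frac{1-\zeta^{l(k+1)}}{(1-\zeta^l)^2}=\Sigma_0+\dots+\Sigma_k=\frac{n-1}2-\frac{k(n-k)}2,\qquad0\le k<n.
\]
Consider variations with $\dot z_0=0$ and, for $j\ge1$,
\[
\dot z_j=\zeta^j\sum_{k=1}^{n-1}\xi_k\zeta^{jk},\qquad\dot\gamma_j=\sum_{k=1}^{n-1}g_k\zeta^{jk},\qquad g_{n-k}=\overline{g_k}.
\]
The formulas above give
\[
\zeta^j\dot E_j=\dot\gamma_0+\sum_{k=1}^{n-1}\Bigl(\frac{k(n-k)}2\xi_k+\Sigma_kg_k\Bigr)\zeta^{jk},\qquad
\dot\mm_k=n(g_{n-k}+k\xi_{n-k})\quad(1\le k\le N).
\]
Now $\dot F\in\mathcal Y$ exactly when $\zeta^j\dot E_j$, $1\le j\le n$, is an imaginary constant. So the $\xi_k$ and $\dot\gamma_0$ produce every value of $\dot F\bmod\mathcal Y$. Next, the choice $\dot\gamma_0=0$, $\xi_k=-2\Sigma_kg_k/(k(n-k))$ gives $\dot F\in\mathcal Y$, $\dot\mm_0=0$ and
\[
\dot\mm_k=\frac{n(k+1)}{n-k}\,g_{n-k},\qquad1\le k\le N.
\]
These values are arbitrary because $n>2N$. Finally, multiplying all strengths by a constant changes only $\mm_0$. This proves the claim.

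Step 3. Conclusion. By the implicit function theorem we can choose $(z,\gamma)$ as a $C^1$ function of $(\rho,A,\beta)$ near $0$ so that (C1) holds and $F\in\mathcal Y$. Fix a small $\rho>0$ and let $\Psi=\Gamma*\vt+A$. By \eqref{layereq}, $\{\Psi-\lambda_j\cdot y,\vt_j\}=0$ for some $\lambda_j\in\R^2$. Let $c_j$ be the center of mass of $\vt_j$. Then \eqref{self} and \eqref{bal} give $F_j=\lambda_j\int\vt_j$ and
\[
\int\vt\,X\cdot\nabla A=\sum_j\int\vt_j\,X\cdot\nabla\Psi=\sum_jX(c_j)\cdot F_j,\qquad X\in\KK .
\]
The right side is a non-degenerate pairing of $\KK$ with $\mathcal Y$ when $c_j=z_j^0$, and hence also for nearby $c_j$. If the left side vanishes for all $X$, then $F=0$, so all $\lambda_j$ vanish. This is (C2).
\end{proof}

\begin{proposition}\label{core}
Let $\Theta$ be as in Theorem \ref{th1}. For every $N$ there is a core of order $N$ all of whose values satisfy $\|\vt-\Theta\|_{C^\ell}<1/\ell$.
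\end{proposition}

\begin{proof}
Apply case (b) of Lemma \ref{layer} to $\theta=\Theta$. A core restricts to a core of any lower order, so we may assume $N\ge(\ell+3)(p+3)$. Let $\vt^0$ be a core of order $N$. Fix $c>0$ such that $\vt^0$ and its derivative are bounded when both arguments have norm at most $c$. Let $\eta$ be small and put $s=\eta^{1/(\ell+3)}$, so that $s^N\le\eta^{p+3}$. The constants below do not depend on $\eta$.

For $a\in\mathcal H$ and $b\in\C^N$ with $\|a\|,|b|\le c$, set
\[
w(y)=\eta s^{-2}\,\vt^0\bigl[a,(s^{N-k}b_k)_{k=1}^N\bigr](y/s),\qquad\nu=w-\eta\de_0 .
\]
Then $\mm_0(\nu)=0$ and $\mm_k(\nu)=\eta s^Nb_k$ for $1\le k\le N$. On $K$ we have
\[
\Gamma*\nu=\frac1{2\pi}\re\sum_{k\ge1}\frac{\mm_k(\nu)}{kz^k}.
\]
Since $\nu$ is supported in $B_s$, this function and its first derivatives in $(a,b)$ are $O(s^N)$ in $C^\ell(K)$. So for $\|A\|\le s^N$ the function $\sigma=\sigma[A+\Gamma*\nu]$ is defined, and it is $O(\eta^3)$ together with its first derivatives in $(a,b)$. By the contraction mapping theorem, the equation
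\[
a(y)=\eta^{-1}(A+\Gamma*\sigma)(sy),\qquad y\in B_2,
\]
has a $C^1$ solution $a=a(A,b)$, with $\partial_ba=O(1)$. Put $\tilde\vt[A,b]=\Theta+\sigma+w$. Then
\[
\|\tilde\vt-\Theta\|_{C^\ell}=O(\eta^3+\eta s^{-2-\ell})=O(s).
\]

We check (C2) for $\tilde\vt$. Let $\Psi=\Gamma*\tilde\vt+A$. By \eqref{layereq}, $\{\Psi,\Theta+\sigma\}=0$. So \eqref{self} and \eqref{bal} give
\[
\int\tilde\vt\,X\cdot\nabla A=\int w\,X\cdot\nabla\Psi,\qquad X\in\KK.
\]
On $B_2$ we have $\Psi(sy)=\eta(\Gamma*\vt^0+a)(y)+\text{const}$. If the integrals above vanish for all $X$, then \eqref{self} and (C2) for $\vt^0$ yield $\{\Psi,w\}=0$, as required.

We turn to the moments. Let $A=0$. The remainder $\sigma-D\sigma[0](\Gamma*\nu)$ and its derivative in $b$ are $O(\eta^{-p}s^{2N})$. By \eqref{trans},
\[
\frac{T_k}{\eta s^N}\,\mm_k(\tilde\vt[0,b])=b_k+O(\eta^{-p-2}s^N)=b_k+O(\eta),\qquad1\le k\le N,
\]
in $C^1(|b|\le c)$. Fix $\eta$ small. Then $b\mapsto(\mm_1,\dots,\mm_N)$ has a non-degenerate zero $b^0$, at which $\mm_0=1+O(s)$.

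For $t$ near $1$, the function $t\,\tilde\vt[A/t,b]$ also satisfies (C2) with the field $A$. The implicit function theorem at $(t,b)=(1/\mm_0,b^0)$ determines $(t,b)$ as a $C^1$ function of $(A,\beta)$ near $0$ so that (C1) holds. This is the required core.
\end{proof}

\section{The reduction}

Let $(x_1,\dots,x_m)$ be a critical point of $\mathcal W$; we drop the stars. Since
\begin{equation}\label{gradW}
\nabla_{x_i}\mathcal W=\kappa_i\nabla h_i(x_i),\qquad h_i=\psi_*-\kappa_i\Gamma(\cdot-x_i),
\end{equation}
we have $\nabla h_i(x_i)=0$. Fix discs $\Om_i\subset\subset\Om$ centered at $x_i$, with disjoint closures. Put $G_{ij}=G$ for $i\ne j$, and $G_{ii}=H$. For distributions $\omega_i$ with compact support in $\Om_i$, define $\mathcal F(\omega)\in(\KK^m)^*$ by
\[
\mathcal F(\omega)(X)=\sum_i\langle\omega_i,X_i\cdot\nabla\psi_i\rangle,\qquad\psi_i=\psi_0+\sum_jG_{ij}\omega_j .
\]
It records the force and the torque on each vortex.

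\begin{lemma}\label{glue}
Let $\vt$ be a core of order $N$. There is $c>0$ such that, for small $\ep$ and all $\beta_1,\dots,\beta_m\in\C^N$ with $|\beta_i|\le c$, there are $A_i\in\mathcal H$, continuous in $\beta$, with the following property. If
\[
\omega_i(x)=\kappa_i\ep^{-2}\vt[A_i,\beta_i]\bigl((x-x_i)/\ep\bigr)
\]
and $\mathcal F(\omega)=0$, then $\sum_i\omega_i$ is stationary.
\end{lemma}

\begin{proof}
Work on a ball where $\vt$ and its derivative are bounded, and consider the system
\[
A_i(y)=\kappa_i^{-1}\bigl(\psi_i(x_i+\ep y)-\psi_i(x_i)\bigr),\qquad y\in B_2 .
\]
Since $G_{ij}$ is smooth on $\overline{\Om_i}\times\overline{\Om_j}$, the right side and its Lipschitz constant in $A$ are $O(\ep)$. So there is a fixed point, continuous in $\beta$. The full stream function satisfies
\[
\psi(x_i+\ep y)=\kappa_i\bigl(\Gamma*\vt[A_i,\beta_i]+A_i\bigr)(y)+\text{const},
\]
and the conclusion follows from (C2).
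\end{proof}

Write $\omega_i=\kappa_i\de_{x_i}+\nu_i$. By criticality and the symmetry of $G$, we have exactly
\begin{equation}\label{LQ}
\mathcal F(\omega)=L\nu+Q(\nu),
\end{equation}
where
\begin{gather*}
L\nu(X)=\sum_j\langle\nu_j,u_j\rangle,\qquad u_j=X_j\cdot\nabla\psi_*+\sum_i\kappa_iX_i(x_i)\cdot\nabla_xG(x_i,\cdot),\\
Q(\nu)(X)=\sum_{i,j}\langle\nu_i,X_i\cdot\nabla G_{ij}\nu_j\rangle .
\end{gather*}
The singular part of $u_j$ at $x_j$ is $\kappa_j(X_j(y)-X_j(x_j))\cdot\nabla\Gamma(y-x_j)=0$. Rigid fields commute with $\Delta$. Therefore $u_j$ is harmonic in $\Om\setminus\{x_i:i\ne j\}$, and the kernels of $Q$ are harmonic in each variable.

Let $\PP$ be the real vector space of all $\nu=(\nu_1,\dots,\nu_m)$ given by finite sums
\begin{equation}\label{multipole}
\langle\nu_i,u\rangle=\sum_{k\ge2}\frac2{k!}\re\bigl(b_{ik}\,\partial_z^ku(x_i)\bigr),\qquad b_{ik}\in\C,
\end{equation}
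for real $u$. Thus $b_{ik}$ is the $k$-th moment of $\nu_i$ about $x_i$. Let
\[
\VV=\{X\in\KK^m:\ L\nu(X)=0\text{ for all }\nu\in\PP\},
\]
so that $L(\PP)$ is the annihilator of $\VV$. Write $\Lambda\nu=\partial_\nn\sum_iG\nu_i$ on $\partial\Om$, where $\nn$ is the outer normal.

\begin{lemma}\label{coker}
Let $X\in\VV$. Then $X_1=\dots=X_m$. Moreover, for all compactly supported distributions $\nu_i$ in $\Om_i$ that annihilate affine functions,
\[
L\nu(X)=0,\qquad Q(\nu)(X)=-\frac12\int_{\partial\Om}(X_1\cdot\nn)(\Lambda\nu)^2 .
\]
\end{lemma}

\begin{proof}
Each $u_j$ is affine near $x_j$, and hence everywhere by unique continuation. This gives $L\nu(X)=0$. It also shows that $u_i-u_j=(X_i-X_j)\cdot\nabla\psi_*$ is bounded near every $x_l$. Since $\kappa_l\ne0$, the field $X_i-X_j$ vanishes at every $x_l$. A rigid field with two zeros vanishes identically, so $X_i=X_j$.

Let the $\nu_i$ be smooth and put $\varphi=\sum_iG\nu_i$. By \eqref{self} and an integration by parts,
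\[
Q(\nu)(X)=-\int_\Om\Delta\varphi\;X_1\cdot\nabla\varphi=-\frac12\int_{\partial\Om}(X_1\cdot\nn)(\partial_\nn\varphi)^2 .
\]
The general case follows by mollification.
\end{proof}

Let $\VV_0=\{X\in\VV:X_1\cdot\nn\equiv0\}$, and let $E\subset(\KK^m)^*$ be its annihilator. By Lemma \ref{coker}, $L\nu$ and $Q(\nu)$ lie in $E$ whenever the $\nu_i$ annihilate affine functions. The next result takes the place of the stability of the critical point.

\begin{proposition}\label{open}
There are a finite dimensional subspace $\PP'\subset\PP$ and a constant $C_0$ such that the following holds for all small $t>0$. For every continuous map $e:\{\nu\in\PP':|\nu|\le C_0t\}\to E$ with $|e|\le t^3$, the equation $L\nu+Q(\nu)+e(\nu)=0$ has a solution.
\end{proposition}

\begin{proof}
Let $X^1,\dots,X^d$ represent a basis of $\VV/\VV_0$, and let $\PP_0=\PP\cap\ker L$.

Step 1. There are $\nu^0,\dots,\nu^d\in\PP_0$ such that, with $\nu(\xi)=\nu^0+\sum_{a=1}^d\xi_a\nu^a$, the map
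\begin{equation}\label{qmap}
\R^d\ni\xi\mapsto\bigl(Q(\nu(\xi))(X^a)\bigr)_{a=1}^d
\end{equation}
has a non-degenerate zero at $\xi=0$.

If $d=0$, take $\nu^0=0$. Otherwise, the functions $w_a=X^a_1\cdot\nn$ on $\partial\Om$ are linearly independent and have mean zero. Put $q(g)=(\int_{\partial\Om}w_ag^2)_a$. The map $\xi\mapsto q(1+\sum_a\xi_aw_a)$ vanishes at $0$. Its derivative there is twice the Gram matrix of the $w_a$, which is invertible.

Suppose that $g\in L^2(\partial\Om)$ is orthogonal to $\Lambda(\PP)$. Then its Poisson integral is affine near $x_1$, so $g$ is the trace of an affine function. Since $\PP_0$ has finite codimension in $\PP$, it follows that the closure $Y$ of $\Lambda(\PP_0)$ has finite codimension in $L^2(\partial\Om)$.

Choose functions $g_j$ with values $\pm1$ that tend weakly to $0$. The projection onto $Y^\perp$ has finite rank, so the distances from $g_j$ and $g_jw_a$ to $Y$ tend to $0$. Also
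\[
q\Bigl(g_j+\sum_a\xi_ag_jw_a\Bigr)=q\Bigl(1+\sum_a\xi_aw_a\Bigr).
\]
Take $j$ large, and choose $\nu^0,\nu^a\in\PP_0$ with $\Lambda\nu^0$ close to $g_j$ and $\Lambda\nu^a$ close to $g_jw_a$ in $L^2$. By Lemma \ref{coker}, the coefficients of the polynomial map \eqref{qmap} are then as close as we wish to those of $-\frac12q(1+\sum_a\xi_aw_a)$. So \eqref{qmap} has a non-degenerate zero. We move it to $0$ by changing $\nu^0$.

Step 2. Let $\PP_1$ be a complement of $\PP_0$ in $\PP$. Consider
\[
\Phi:\R^d\times\PP_1\to E,\qquad\Phi(\xi,\nu')=L\nu'+Q(\nu(\xi)).
\]
The two spaces have the same finite dimension. Since $Q(\nu^0)$ annihilates $\VV$, it belongs to $L(\PP_1)$, so $\Phi$ has a zero $(0,\nu_0')$. The derivative there is injective. Indeed, for an element of its kernel, evaluation on the $X^a$ shows that the first component vanishes, and $L$ is injective on $\PP_1$. Hence $\Phi$ has degree $\pm1$ on a small ball about this zero.

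Let $\PP'$ be spanned by $\PP_1$ and $\nu^0,\dots,\nu^d$, and substitute $\nu=t\nu(\xi)+t^2\nu'$. On the ball we have $|\nu|\le C_0t$ and
\[
t^{-2}\bigl(L\nu+Q(\nu)+e(\nu)\bigr)=\Phi(\xi,\nu')+O(t).
\]
For small $t$ the left side therefore has nonzero degree, and so it has a zero.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $J\ge2$ bound the orders $k$ that occur in \eqref{multipole} for $\nu\in\PP'$. Fix $\ell\ge1$ and put
\[
N=3(J+\ell),\qquad t=\ep^{J+\ell}.
\]
Take the core of order $N$ given by Proposition \ref{core}. For $\nu\in\PP'$ with $|\nu|\le C_0t$, set $\beta_{ik}=b_{ik}/(\kappa_i\ep^k)$, where $b_{ik}=0$ for $k=1$ and for $k>J$. Then $\beta=O(\ep^\ell)$, so Lemma \ref{glue} applies for small $\ep$. It gives vorticities $\omega_i$ that depend continuously on $\nu$.

By (C1), $\tilde\nu_i=\omega_i-\kappa_i\de_{x_i}$ has the same moments about $x_i$ as $\nu_i$, up to order $N$. In particular it annihilates affine functions. It is supported in $B_\ep(x_i)$ and has bounded total variation. So for $u$ harmonic on a fixed disc about $x_i$, Taylor's formula gives
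\begin{equation}\label{tail}
|\langle\tilde\nu_i-\nu_i,u\rangle|\le C\ep^{N+1}\sup|u| .
\end{equation}
By \eqref{LQ}, Lemma \ref{coker} and \eqref{tail}, the continuous map $e(\nu)=\mathcal F(\omega)-L\nu-Q(\nu)$ takes values in $E$, and $|e|\le C\ep^{N+1}\le t^3$ for small $\ep$. Proposition \ref{open} gives $\nu$ with $\mathcal F(\omega)=0$.

The corresponding $\omega_\ep=\sum_i\omega_i$ is stationary and satisfies (i). By \eqref{tail}, the difference $G\omega_\ep+\psi_0-\psi_*=\sum_iG\tilde\nu_i$ is $O(t)$ in $C^\ell$ away from the $x_i$. Thus there is $\ep_\ell>0$ such that, for $\ep\le\ep_\ell$,
\[
\|\Theta_{i,\ep}-\Theta\|_{C^\ell}<\frac1\ell,\qquad\|G\omega_\ep+\psi_0-\psi_*\|_{C^\ell(\overline\Om\setminus\bigcup_iB_{1/\ell}(x_i))}\le\ep^\ell .
\]
We may assume that $\ep_\ell$ decreases to $0$. Using the $\ell$-th family for $\ep_{\ell+1}<\ep\le\ep_\ell$, we obtain (ii) and (iii).

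Conversely, for any family as in the theorem, \eqref{self} and \eqref{bal} give $\int\omega_i\nabla\psi_i=0$. Letting $\ep\to0$, we find $\kappa_i\nabla h_i(x_i)=0$. By \eqref{gradW}, the configuration is critical.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
After a similarity we may assume that $x^*=0$ and $e=(1,0)$, and that a Riemann map $\phi:\Om\to B_1$ has the form $\phi(z)=z+a_2z^2+az^3+bz^4+\cdots$. Then
\[
2\pi H(z,w)=-\ln\Bigl|\frac{\phi(z)-\phi(w)}{z-w}\Bigr|+\ln\bigl|1-\phi(z)\overline{\phi(w)}\bigr| .
\]
The condition $\nabla R(0)=0$ means $a_2=0$. With $S(z)=\partial_z^2H(z,w)|_{w=z}$ we then find
\[
2\pi R=-|z|^2-\re(3az^2+4bz^3)+O(|z|^4),\qquad4\pi S=-2a-8bz+O(|z|^2).
\]
So $0$ is a fold point in the direction $e$ exactly when $a_2=0$, $a=-\frac13$ and $\re b\ne0$. In that case, writing $z=z_1+\ii z_2$,
\begin{equation}\label{RS}
2\pi R=-2z_2^2-4\re(bz^3)+O(|z|^4),\qquad4\pi S=\tfrac23-8bz+O(|z|^2).
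\end{equation}

The function $w/(1-w^2/3)$ is univalent for $|w|<\sqrt3$. So for small $\tau$ the map in the statement is univalent near $\overline{B_1}$. Its inverse is $z-z^3/3-\tau z^4+\cdots$, which proves the last assertion.

Now suppose that $\de$ is small and that a nonzero stationary $\omega\in C_c^1(B_\de)$ has one sign. Since $\psi_0=0$, we may normalize $\mu=\omega\,dx$ to be a probability measure. Put
\[
h=H\omega,\qquad c=c_1+\ii c_2=\int z\,d\mu,\qquad\mm=\int(z-c)^2\,d\mu .
\]
As $S(0)\ne0$, Proposition \ref{key} applies and provides a number $0<\DD\le C\de$. By \eqref{key2} we have $|\mm|\le C\DD$. Applying \eqref{key2} to Taylor remainders, we get
\begin{equation}\label{expand}
\int u\,d\mu=u(c)+\re\bigl(\mm\,\partial_z^2u(c)\bigr)+O(\de\DD\sup|u|)
\end{equation}
for real $u$ harmonic on a fixed disc about $0$. In the same way, \eqref{key1} gives
\[
\DD=8\pi\int(z-c)\,\partial_zh\,d\mu=8\pi\,\partial_z^2h(c)\,\mm+O(\de\DD).
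\]
Since $\partial_z^2h(c)=S(0)+O(\de)$, it follows that
\begin{equation}\label{m2}
\mm=\frac{\DD}{8\pi S(0)}+O(\de\DD).
\end{equation}

For $j=1,2$, the kernel $H_j=(\partial_{z_j}+\partial_{w_j})H$ is symmetric and harmonic in each variable. On the diagonal, $H_j=\partial_jR$ and $\partial_z^2H_j=\partial_jS$. By \eqref{key1}, $\iint H_j\,d\mu\,d\mu=0$. Using \eqref{expand} in each variable, and then \eqref{m2}, we obtain
\[
\partial_jR(c)+\frac{\DD}{4\pi}\re\frac{\partial_jS(0)}{S(0)}=O(\de\DD).
\]
By \eqref{RS}, the equation for $j=2$ gives $c_2=O(|c|^2+\DD)$, and the equation for $j=1$ reads
\[
12\re(bc^2)+6\DD\re b=O(|c|^3+\de\DD).
\]
Since $c^2=|c|^2+2\ii c_2c$ and $|c|\le\de$, we arrive at
\[
(12|c|^2+6\DD)\re b=O\bigl(\de(|c|^2+\DD)\bigr).
\]
This is impossible for small $\de$, because $\re b\ne0$ and $\DD>0$.
\end{proof}

\appendix

\section{Estimates for nonnegative vorticity}

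We show here that a single isoperimetric deficit controls the higher moments of a concentrated nonnegative vortex. The first lemma follows Hurwitz's proof of the isoperimetric inequality.

\begin{lemma}\label{curve}
Let $\gamma$ be a positively oriented $C^1$ Jordan curve of length $2\pi r$ that bounds $D$, and let $q>0$ be continuous on $\gamma$. Put
\[
M=\oint q\,ds,\qquad T=\oint\frac{ds}q,\qquad\alpha^2=1-\frac{4\pi|D|}{MT}\in[0,1).
\]
There are absolute constants $\alpha_0,C>0$ with the following property. If $\alpha\le\alpha_0$, there is $c\in D$ such that $r/2\le|z-c|\le2r$ on $\gamma$, and both measures $q\,ds/M$ and $ds/(qT)$ differ from $dz/(2\pi\ii(z-c))$ by at most $C\alpha$ in total variation.
\end{lemma}

\begin{proof}
Scale so that $r=1$. The isoperimetric and Cauchy--Schwarz inequalities give $4\pi|D|\le4\pi^2\le MT$. Hence $|D|/\pi$ and $4\pi^2/(MT)$ both lie in $[1-\alpha^2,1]$.

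The densities $P_1=q/M$ and $P_2=1/(qT)$ satisfy $\sqrt{P_1P_2}=(MT)^{-1/2}$, so $\oint(\sqrt{P_1}-\sqrt{P_2})^2ds\le2\alpha^2$. By the Cauchy--Schwarz inequality, both are within $C\alpha$ of $(MT)^{-1/2}$ in $L^1$. Hence both are within $C\alpha$ of $1/(2\pi)$.

Write $z(s)=c+\sum_{k\ne0}d_ke^{\ii ks}$, where $s$ is arc length. Then $\sum k^2|d_k|^2=1$ and $\sum k|d_k|^2=|D|/\pi\ge1-\alpha^2$. It follows that $\sum_{k\ne1}k^2|d_k|^2\le2\alpha^2$. So $z-c=d_1e^{\ii s}+O(\alpha)$ in $H^1$ and in $L^\infty$, with $|d_1|=1+O(\alpha^2)$. For small $\alpha$, the curve therefore winds once around $c$, satisfies the stated distance bounds, and has $z'/(\ii(z-c))=1+O(\alpha)$ in $L^2$.
\end{proof}

\begin{proposition}\label{key}
Let $0\in\Om$ and $\partial_z^2H(0,0)\ne0$. There is $C$ such that the following holds for small $\de$. Let $\omega\in C_c^1(B_\de)$ satisfy $\omega\ge0$, $\int\omega=1$ and $\{G\omega,\omega\}=0$. Put $\mu=\omega\,dx$, $h=H\omega$ and $c=\int z\,d\mu$. Then there is a real number $0<\DD\le C\de$ such that
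\begin{equation}\label{key1}
\int\partial_zh\,d\mu=0,\qquad8\pi\int z\,\partial_zh\,d\mu=\DD,
\end{equation}
and, for every holomorphic $g$ on $B_\de$,
\begin{equation}\label{key2}
\Bigl|\int g\,d\mu\Bigr|\le C\DD\sup_{z\in B_\de}\frac{|g(z)|}{|z-c|^2}.
\end{equation}
\end{proposition}

\begin{proof}
Step 1. Streamlines. Let $\psi=G\omega\in C^2$ and $q=|\nabla\psi|$. Almost everywhere on $\{q=0\}$ we have $\omega=-\Delta\psi=0$. By Sard's theorem and the coarea formula, $\mu$-almost every $x$ therefore lies on a regular level of $\psi$ and has $\omega(x)>0$. We consider only such points.

The streamline $\gamma_x$ through $x$ is a Jordan curve on which $\omega$ is constant. So it bounds a domain $D_x\subset B_\de$. Since $\psi$ is superharmonic, $\psi>\psi(x)$ in $D_x$. Let $r_x,M_x,T_x,\alpha_x,c_x$ be the quantities of Lemma \ref{curve} for $\gamma_x$. By Green's formula,
\begin{equation}\label{sweep}
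\int_{D_x}u\,d\mu=\oint_{\gamma_x}uq\,ds\quad\text{for harmonic }u .
\end{equation}
In particular $M_x=\mu(D_x)$. The flow preserves $\mu$. So for every measurable union $O$ of streamlines and every bounded $u$,
\begin{equation}\label{avg}
\int_Ou\,d\mu=\int_O\langle u\rangle_x\,d\mu(x),\qquad\langle u\rangle_x=\frac1{T_x}\oint_{\gamma_x}\frac{u\,ds}q .
\end{equation}
Next, $(\psi-\psi(x))\mathbf 1_{D_x}=\Gamma*(\omega\mathbf 1_{D_x}-q\,ds|_{\gamma_x})$. Hence $h+\Gamma*(\omega\mathbf 1_{D_x^c}+q\,ds|_{\gamma_x})$ is constant in $D_x$. Differentiating twice, we get
\begin{equation}\label{strain}
-4\pi\,\partial_z^2h(w)=\oint_{\gamma_x}\frac{q\,ds}{(z-w)^2}+\int_{D_x^c}\frac{d\mu(z)}{(z-w)^2},\qquad w\in D_x .
\end{equation}

Step 2. The deficit. On $\gamma_x$ we have $2\partial_z\psi=-q\bar\nn$, where $\nn$ is the outer normal of $D_x$. So $\langle\partial_z\psi\rangle_x=0$ and $\langle z\partial_z\psi\rangle_x=-|D_x|/T_x$. By antisymmetry,
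\[
\int\partial_z(\Gamma*\omega)\,d\mu=0,\qquad\int z\,\partial_z(\Gamma*\omega)\,d\mu=-\frac1{4\pi}.
\]
Thus \eqref{avg} gives \eqref{key1} with
\[
\DD=1-8\pi\int\frac{|D_x|}{T_x}\,d\mu=1-2\int M_x(1-\alpha_x^2)\,d\mu .
\]
By \eqref{key1}, $\DD=O(\de)$. Let $\iota_x=\mu\{y:y\notin D_x,\ x\notin D_y\}$. Then
\begin{equation}\label{three}
1=M_x+\iota_x+\mu\{y:x\in D_y\}.
\end{equation}
Integrating in $x$ gives $1=\int(2M_x+\iota_x)\,d\mu$. Therefore
\begin{equation}\label{deficit}
\DD=\int(2M_x\alpha_x^2+\iota_x)\,d\mu(x)\ge0 .
\end{equation}

Step 3. Outer streamlines. The set of $x$ with $\mu\{\psi<\psi(x)\}\le\frac18$ has measure at least $\frac18$. By \eqref{deficit}, it contains a point $x_0$ with $2M_{x_0}\alpha_{x_0}^2+\iota_{x_0}\le8\DD$. If $x_0\in D_y$, then $\psi(y)<\psi(x_0)$. So \eqref{three} gives $M_{x_0}\ge\frac34$ for small $\de$, and then $\alpha_{x_0}\le C\sqrt\DD\le\alpha_0$. Put
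\[
\GG=\{x:\ x_0\in D_x,\ \alpha_x\le\alpha_0\},\qquad\mathcal B=D_{x_0}^c\setminus\GG .
\]
Whenever $x_0\in D_x$ we have $D_{x_0}\subset D_x$ and $M_x\ge\frac34$. So \eqref{deficit} and the bound on $\iota_{x_0}$ give
\begin{equation}\label{good}
\mu(\GG)\le\tfrac14,\qquad\int_\GG\alpha_x^2\,d\mu\le C\DD,\qquad\mu(\mathcal B)\le C\DD .
\end{equation}

Step 4. For $x\in\GG\cup\{x_0\}$ we have
\begin{equation}\label{size}
r_x^2+|c_x-c|\le C(\alpha_x+\sqrt\DD).
\end{equation}

Use \eqref{strain} with $w=c_x$. For small $\de$, the left side is bounded away from zero. By Lemma \ref{curve}, the first term on the right is $O(\alpha_x/r_x^2)$. Outside $D_x$ we have $|z-c_x|\ge r_x/2$, so $\mathcal B$ contributes $O(\DD/r_x^2)$ to the second term.

If $y\in\GG\setminus D_x$, then $D_x\subset D_y$. Both $c_x$ and $c_y$ then lie inside $\gamma_y$, and
\[
\oint_{\gamma_y}\frac{dz}{(z-c_y)(z-c_x)^2}=0 .
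\]
So Lemma \ref{curve} gives $\langle(z-c_x)^{-2}\rangle_y=O(\alpha_y/r_x^2)$. By \eqref{avg} and \eqref{good}, $\GG$ contributes $O(\sqrt\DD/r_x^2)$. This proves the bound on $r_x^2$. Taking $x=x_0$, we see that $\DD>0$.

For the centers, split the identity $\int(z-c)\,d\mu=0$ over $D_x$ and its complement. By \eqref{sweep}, \eqref{avg}, \eqref{good} and Lemma \ref{curve},
\[
\tfrac34|c_x-c|\le\int_\GG|c_y-c|\,d\mu(y)+C(\alpha_x+\sqrt\DD).
\]
Integrating over $\GG$ and using $\mu(\GG)\le\frac14$, we find that the integral on the right is $O(\sqrt\DD)$. This proves \eqref{size}.

Step 5. Let $g$ be holomorphic with $|g(z)|\le|z-c|^2$, and let $x\in\GG\cup\{x_0\}$. By \eqref{size},
\[
|g(c_x)|\le C(\alpha_x^2+\DD),\qquad\sup_{\gamma_x}|g|\le C(\alpha_x+\sqrt\DD).
\]
By Cauchy's formula, the mean of $g$ over $\gamma_x$ with respect to either measure of Lemma \ref{curve} is
\[
g(c_x)+O\Bigl(\alpha_x\sup_{\gamma_x}|g|\Bigr)=O(\alpha_x^2+\DD).
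\]
Now use \eqref{sweep} on $D_{x_0}$, \eqref{avg} on $\GG$, and the trivial bound on $\mathcal B$. By \eqref{good}, each of the three parts of $\int g\,d\mu$ is $O(\DD)$. This is \eqref{key2}.
\end{proof}

\end{document}
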